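\documentclass[a4paper,10pt]{article}

\usepackage{amsmath,amssymb,latexsym,theorem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Wall}{\mathcal{W}}
\newcommand{\Tbv}{\mathcal{T}_{\mathrm{BV}}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\proof}{\noindent\textit{Proof:} }
\newcommand{\qed}{\hspace*{\fill}$\Box$\par\medskip}
\newcommand{\topic}[1]{\medskip\noindent\textit{#1}}
\newcommand{\step}[1]{\smallskip\noindent\underline{Step #1:}}

\theoremstyle{break}
\newtheorem{definition}{Definition}[section]
\newtheorem{thm}[definition]{Theorem}
\newtheorem{lem}[definition]{Lemma}
\newtheorem{prop}[definition]{Proposition}
\numberwithin{equation}{section}

\title{Minimality and its failure for smooth quasiperiodically forced
circle diffeomorphisms}
\author{Claude}
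\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
J\"ager and Keller proved that a sufficiently smooth quasiperiodically
forced circle diffeomorphism without regular invariant graphs is
topologically transitive, and asked whether it is minimal. We show that
this is true for a generic forcing frequency and Diophantine fibrewise
rotation number, but false, even in class $C^\infty$, for every
Diophantine forcing frequency. The same method gives $C^\infty$
diffeomorphisms of the two-torus which are topologically, but not
smoothly, conjugate to a Diophantine translation.
\end{abstract}

\section{Introduction}

By Denjoy's theorem, a $C^2$ circle diffeomorphism without periodic
points is minimal. One would like to know how much of this survives when
the map is driven by an irrational rotation with frequency $\omega$.
J\"ager and Keller \cite{JK} considered the class $\Tbv$, defined by a
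bounded variation condition on the derivative. They proved that
$T\in\Tbv$ is topologically transitive unless it has a regular invariant
graph, and that such a graph forces the fibrewise rotation number
$\rho_T$ to depend rationally on $\omega$. They left open whether
transitivity can be replaced by minimality.

J\"ager and Stark \cite{JS} then showed that, in the absence of these
graphs, bounded deviations from the average rotation give a
semi-conjugacy to a translation. B\'eguin, Crovisier, J\"ager and Le Roux
\cite{BCJL} constructed transitive non-minimal systems by blowing up a
curve. Their fibre maps are $C^1$, and they indicate how one might reach
$C^{1+\alpha}$. This is below the regularity required in \cite{JK}, and
they record the question as open for $C^2$ maps, even with Diophantine
$\omega$. The recent non-minimal examples of Liu \cite{Liu} are
homeomorphisms. Outside the class of skew products, there are
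$C^{3-\eps}$ diffeomorphisms that are semi-conjugate but not conjugate to
a minimal translation, due to McSwiggen \cite{Mc} and to Passeggi and
Sambarino \cite{PS}.

The answer to the question turns out to depend on the arithmetic of
$\omega$, in the direction opposite to the one suggested by KAM theory.
In Section \ref{sec:setting} we show that the conclusion of \cite{JK}
can indeed be strengthened for a residual set of frequencies (Theorem
\ref{thm:generic}):
\begin{quote}\textit{For generic $\omega$, every $C^2$ system with
Diophantine $\rho_T$ is minimal.}\end{quote}
Some regularity in the base variable is needed for this. In Section
\ref{sec:walls} we construct, for \emph{every} rotation vector,
non-minimal systems in $\Tbv$ whose fibre maps are $C^\infty$ (Theorem
\ref{thm:bv}). Section \ref{sec:amp} provides the tool which makes this
construction smooth in both variables, and Section \ref{sec:smooth}
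contains our main result, Theorem \ref{thm:main}:
\begin{quote}\textit{Let $\omega$ be Diophantine and let $1,\omega,\rho$
be rationally independent. Then there is a $C^\infty$ quasiperiodically
forced circle diffeomorphism which is semi-conjugate to the translation
by $(\omega,\rho)$, has no regular invariant graph and is transitive, but
is not minimal.}\end{quote}
A variant, Theorem \ref{thm:conj}, shows that the Herman--Yoccoz theorem
does not carry over either. It gives $C^\infty$ systems which are
topologically conjugate to this translation, but by no H\"older
continuous conjugacy. This answers Question 1 of Fayad and Krikorian
\cite{FK} in the negative.

Our examples are limits of conjugates of a translation, as in the method
of Anosov and Katok \cite{AK}, but the translation stays fixed and may be
Diophantine. The part usually played by Liouville approximation is taken
over by strong contraction along finite pieces of orbits, which magnifies
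the effect of very small perturbations. For linear cocycles this idea
appears in the work of Wang and You \cite{WY}, which builds on that of
Young \cite{Yo}. The use of distribution functions of fibre measures as
conjugacies is borrowed from \cite{BCJL}. We do not settle the
real-analytic case, nor that of projective cocycles.

\section{Rotation numbers and fibred conjugacies}\label{sec:setting}

A \emph{system} is a homeomorphism of $\T^2$, homotopic to the identity,
of the form
\[
 T(\theta,x)=(\theta+\omega,T_\theta(x)),
\]
with $\omega$ irrational. For a lift $\widehat T$ to $\T^1\times\R$, the
quotients $(\widehat T^n_\theta(x)-x)/n$ converge uniformly to a constant
\cite{He}, whose class mod $1$ is $\rho_T$. The class $\Tbv$ consists of
the systems whose fibre maps are diffeomorphisms, with $DT_\theta(x)$
continuous in $(\theta,x)$ and
$\int\mathrm{Var}(\log DT_\theta)\,d\theta<\infty$. About regular
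invariant graphs we only need the following.

\begin{thm}[{\cite[Lemma 3.9 and Theorem 4.4]{JK}}]\label{thm:jk}
If $T\in\Tbv$ and $1,\omega,\rho_T$ are rationally independent, then $T$
has no regular invariant graph and is topologically transitive.
\end{thm}
For a real number $x$, we write $\|x\|$ for its distance to $\Z$. We call
$\omega$ \emph{Diophantine} if $\inf_{k\geq1}k^\tau\|k\omega\|>0$ for
some $\tau$.

\topic{Generic frequencies.} The set $D$ in the next theorem can be taken
to be the set of all Diophantine numbers, and the regularity assumptions
hold for every $C^2$ diffeomorphism.

\begin{thm}\label{thm:generic}
Let $D\subset\T^1$ be a countable union of compact sets of irrational
numbers. There is a residual set of frequencies $\omega$ for which the
following holds. If $T$ is H\"older continuous, $\log DT_\theta$ is
Lipschitz in $x$ uniformly in $\theta$, and $\rho_T\in D$, then $T$ is
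minimal.
\end{thm}
\proof
Write $D$ as an increasing union of compact sets $D_n$. Let
$\mathcal C_n$ be the set of families $(T_\theta)$ for which
$\log DT_\theta$ is $n$-Lipschitz and
$\|T_\theta(x)-T_{\theta'}(x)\|\leq n\|\theta-\theta'\|^{1/n}$. These
sets increase with $n$ and are compact in the uniform topology. Let $E_n$
be the set of irrational $\omega$ over which some $T$ in $\mathcal C_n$
with $\rho_T\in D_n$ has a forward orbit missing a ball of radius $1/n$.
It suffices to show that $E_n$ is nowhere dense. We prove that its
closure contains no reduced fraction $p/q$ with $q>4n$.

Otherwise there are such systems $T_k$, converging together with their
lifts to a skew product $T$ in $\mathcal C_n$ over the rotation by $p/q$.
The rotation number of the lifted circle diffeomorphism
$g_\theta=\widehat T^q_\theta$ is continuous in $\theta$. Suppose it is a
rational constant $\beta$. Then $|g_\theta^j(x)-x-j\beta|\leq1$ for all
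$\theta,x,j$. For fixed $j$ and large $k$ the same holds for
$\widehat T_k^{jq}$ with the bound $2$, so the rotation number of
$\widehat T_k$ is within $2/(jq)$ of $\beta/q$. Thus
$\rho_{T_k}\to\beta/q$, contradicting $\rho_{T_k}\in D_n$.

Hence some $g_{\theta_0}$ has irrational rotation number. By Denjoy's
theorem \cite[Section 12.1]{KH}, $T$ is minimal on the union of the $q$
fibres over $\theta_0+\Z/q$. So there is $j$ such that the first $j$
points of any $T$-orbit starting over $\theta_0$ meet every ball of
radius $1/(2n)$. For large $k$, every $T_k$-orbit starting close enough
to this fibre therefore meets every ball of radius $1/n$. But every
forward orbit of $T_k$ comes arbitrarily close to this fibre, a
contradiction.
\qed

\topic{Fibred conjugacies.} From now on $\omega$ and $\rho\in\R$ are
fixed, and $R_\alpha(\theta,z)=(\theta+\omega,z+\alpha)$. Let $\G$ be the
group of diffeomorphisms $f(\theta,z)=(\theta,z+u(\theta,z))$ of
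$\T^1\times\R$ with $u\in C^\infty(\T^2)$. We write $f=\id+u$, and also
regard $f$ as a map of $\T^2$. Products denote compositions. For $m\in\N$
put
\[
 f^{[m]}_\theta(y)=\tfrac1m f_\theta(my),\qquad
 \Delta_\alpha f=fR_\alpha f^{-1}R_\alpha^{-1}\in\G .
\]
The map $f\mapsto f^{[m]}$ is a homomorphism, and
\begin{equation}\label{eq:delta}
 \Delta_\alpha(f^{[m]})=(\Delta_{m\alpha}f)^{[m]},\qquad
 \Delta_\alpha(fg)=f(\Delta_\alpha g)f^{-1}\,\Delta_\alpha f .
\end{equation}
For $V\in C^\infty(\T^2)$, $\exp V\in\G$ is the time-one map of the
vector field $V\partial_z$.

Given an integer $d\geq0$ and a weight $W\geq1$, we use the norms
\[
 \|u\|_j=\max\{W^{-\mu}\sup|\partial_\theta^\mu\partial_z^\nu u| :
 \mu\leq d,\ \mu+\nu\leq j\}.
\]
They are invariant under translations. The following facts come from the
chain rule, because the elements of $\G$ do not move $\theta$. The
constants $C$ depend on $j\geq1$ and $C_0$, but not on $W$.
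\begin{itemize}
\item[(C1)] $\|uv\|_j\leq C\|u\|_j\|v\|_j$. If $\|f-\id\|_j\leq C_0$,
then $\|u\circ f\|_j\leq C\|u\|_j$ and
$\|u\circ f-u\|_j\leq C\|u\|_{j+1}\|f-\id\|_j$.
\item[(C2)] If $\sigma=\sum_i\|f_i-\id\|_j$ is small, then the product of
the $f_i$ and its inverse are within $C\sigma$ of $\id$, whatever the
number of factors. If $\|V\|_j\leq C_0$, then
$\|\exp V-\id\|_j\leq C\|V\|_j$.
\item[(C3)] If $\|h^{\pm1}-\id\|_{j+1}\leq C_0$ and $\|f-\id\|_j\leq1$,
then $\|hfh^{-1}-\id\|_j\leq C\|f-\id\|_j$.
\end{itemize}
For large maps we use $|f|_j=2+\|f-\id\|_{C^j}+\|f^{-1}-\id\|_{C^j}$,
with the ordinary $C^j$ norms. With an exponent $C$ depending only on
$j$, and for $\|\phi-\id\|_{C^j}\leq1$,
\begin{equation}\label{eq:poly}
\begin{gathered}
 |fg|_j\leq(|f|_j|g|_j)^C,\qquad |f^{[m]}|_j\leq m^j|f|_j,\\
 \|f\phi f^{-1}-\id\|_{C^j}\leq|f|_{j+1}^C\,\|\phi-\id\|_{C^j}.
\end{gathered}
\end{equation}

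All our examples are obtained as follows. We construct $H_n,h_n\in\G$ and
$m_n\in\N$ with
\begin{equation}\label{eq:scheme}
 H_{n+1}=H_nh_n^{[m_n]},\qquad m_{n+1}\geq2m_n,\qquad
 \sup_n\|h_n-\id\|_0<\infty .
\end{equation}
The systems $T_n=H_nR_\rho H_n^{-1}$ then satisfy
\begin{equation}\label{eq:phi}
 T_{n+1}=\phi_nT_n,\qquad
 \phi_n=H_n(\Delta_{m_n\rho}h_n)^{[m_n]}H_n^{-1}.
\end{equation}

\begin{lem}\label{lem:limit}
Suppose $\sum_n\sup_\theta\|(\phi_n)_\theta-\id\|_{C^j}<\infty$ for all
$j$. Then $T_n$ converges uniformly to a system $T\in\Tbv$ whose fibre
maps are $C^\infty$ diffeomorphisms, depending continuously on $\theta$
in the $C^\infty$ topology. The maps $H_n^{-1}$ converge uniformly to a
fibre-preserving semi-conjugacy $\pi$ with $\pi T=R_\rho\pi$, and
$\rho_T=\rho \bmod 1$. If $\sum_n\|\phi_n-\id\|_{C^j}<\infty$ for all
$j$, then $T$ is a $C^\infty$ diffeomorphism.
\end{lem}
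\proof
Once the derivatives of the $T_n$ of order less than $j$ are known to be
bounded, the chain rule gives
$\|T_{n+1}-T_n\|_{C^j}\leq C\|\phi_n-\id\|_{C^j}(1+\|DT_n\|_{C^{j-1}})$,
both on each fibre and on $\T^2$. Convergence follows by induction on
$j$. The fibre derivative of the limit is a convergent product of
positive factors, hence positive. Finally
$|H_{n+1}^{-1}-H_n^{-1}|\leq\|h_n-\id\|_0/m_n$ is summable, and we can
pass to the limit in $H_n^{-1}T_n=R_\rho H_n^{-1}$. As $\pi-\id$ is
bounded, $\rho_T=\rho\bmod1$.
\qed

\section{Walls and non-minimal systems}\label{sec:walls}

We want an open set $U$ which is avoided by longer and longer orbits of
the $T_n$. To achieve this we keep $H_n^{-1}(U)$ close to a fixed system
of ``walls'', read in slowly varying coordinates. The walls have doors,
through which orbits can be guided at the next step.

Put $K=1000$ and $\psi(s)=2\|s\|$. Fix a smooth $\chi:\T^1\to[0,1]$ which
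equals $0$ near $0$ and $1$ near $\frac12$. Let $\Wall\subset\T^3$ be the
compact set of all $(t,s,\zeta)$ for which there are integers $|n|\leq6$
and $|n'|\leq12$ with
\begin{align}
 &\|\zeta-2n\chi(t)+2\psi(s)\|\leq12/K, \label{eq:w1}\\
 &\zeta-2(n+n'/K)\chi(t)\in\Z/K. \label{eq:w2}
\end{align}
It contains $(0,0,0)$. Distances in $\T^3$ refer to the maximum metric.

\begin{lem}\label{lem:path}
There is $\eps\in(0,1/(8K))$ with the following property. Let $S\in\N$,
and let $t,\zeta_0:\R\to\R$ be $\eps$-Lipschitz and $S$-periodic mod $1$.
Then there is a $3$-Lipschitz function $\zeta$ such that $\zeta-\zeta_0$
is $S$-periodic, $|\zeta-\zeta_0|\leq1$, and $(t(s),s,\zeta(s))$ has
distance at least $4\eps$ from $\Wall$ for all $s$.
\end{lem}
\proof
For given $t$, condition (\ref{eq:w2}) allows at most $13\cdot25=325$
values of $\zeta$ mod $1/K$. So for each $j\in\Z$ we can choose $y_j$
within $1/K$ of $\zeta_0(j)$ and at distance at least $1/(650K)$ from all
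the values allowed for $t(j)$. If $\eps$ is small, then $(t(s),s,y_j)$ is
$4\eps$-far from $\Wall$ whenever $|s-j|\leq1$. Also
$|y_{j+1}-y_j|\leq3/K$.

As $s$ runs through $[j,j+\frac12]$, the point $2\psi(s)$ goes twice
around the circle at constant speed. Since $13\cdot60<K$, there is $s_j$
in this interval with
\[
 \|y_j-2n\chi(t(j))+2\psi(s_j)\|\geq30/K\qquad\text{for all }|n|\leq6 .
\]
Let $s\in[s_j,s_j+1/K]$ and let $\zeta$ lie between $y_j$ and $y_{j+1}$.
Then at all points within $4\eps$ of $(t(s),s,\zeta)$ the left side of
(\ref{eq:w1}) is at least $(30-4-3)/K-O(\eps)>12/K$.

Now let $\zeta$ move linearly from $y_j$ to $y_{j+1}$ on $[s_j,s_j+1/K]$,
and keep it constant between these intervals. The choices of
$y_j-\zeta_0(j)$ and $s_j-j$ can be made $S$-periodically.
\qed

This $\eps$ is fixed for the rest of the paper.

\begin{definition}[Frames]
A \emph{pair of size $L$} consists of integers $p,q$ such that
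$\|p\omega\|=1/L$, $1\leq p\leq L$, and $q\geq L^2$ is the denominator of
a convergent of $\omega$. A \emph{frame for $m$} is a pair together with
an integer $l$ such that $|l|\leq2q$ and $\|l\omega-m\rho\|\leq4/q$.

A map $H\in\G$ \emph{confines} $U\subset\T^2$ in this frame if, for all
$(\theta,y)\in H^{-1}(U)$, the point $(q\theta,p\theta,my-l\theta)$ has
distance less than $\eps$ from $\Wall$.
\end{definition}
There are pairs of arbitrarily large size, and every pair extends to a
frame. Indeed, if $\omega_q$ is the convergent with denominator $q$, then
$|\omega-\omega_q|<q^{-2}$, and there is $0\leq l<q$ with
\begin{equation}\label{eq:l}
 \|l\omega_q-m\rho\|\leq1/(2q),\qquad\text{hence}\qquad
 \|l\omega-m\rho\|\leq2/q .
\end{equation}
Given $H$ and a frame, the largest set confined by $H$ is open and
non-empty.

\begin{lem}\label{lem:avoid}
In the situation of Lemma \ref{lem:limit}, suppose that a non-empty open
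set $U$ is confined by each $H_n$, in a frame for $m_n$ of size
$L_n\to\infty$. Then $T$ is not minimal.
\end{lem}
\proof
By (\ref{eq:w2}), $\zeta\in\Z/K$ on $\Wall$ when $t$ is near $0$. Along
the $R_\rho$-orbit of $(0,1/(2Km_n))$, and for times $|k|\leq L_n$, the
coordinates $q\theta$ and $m_ny-l\theta$ stay within $4/L_n$ of $0$ and
$1/(2K)$. The $4/L_n$-error tends to $0$, and the set of points
$(0,s,1/(2K))$ is at least $4\eps$ away from $\Wall$, as we may assume by
the choice of $\eps$. So for large $n$, some orbit of $T_n$ avoids $U$
for $|k|\leq L_n$. A limit of the initial points has a $T$-orbit which
avoids $U$.
\qed

The next lemma passes from one frame to a finer one.

\begin{lem}\label{lem:steer}
There are absolute constants $L_0$ and $C_j$ such that the following
holds. Let $(p,q,l)$ be a frame for $m$ of size $L\geq L_0$, and let
$(p',q')$ be a pair of size $L'\geq q$. Then there are a frame
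$(p',q',l')$ for $2m$ and a map $h\in\G$ such that:
\begin{itemize}
\item[(a)] For all $d$, $j$ and $W\geq q'$,
\[
 \|h^{\pm1}-\id\|_j\leq C_j,\qquad\|\Delta_{m\rho}h-\id\|_j\leq C_j/L .
\]
\item[(b)] If $H$ confines $U$ in the frame $(p,q,l)$, and $e,g\in\G$
move points by at most $\eps/4$, then $H(ehg)^{[m]}$ confines $U$ in the
frame $(p',q',l')$.
\end{itemize}
\end{lem}
\proof
Let $\omega'$ be the convergent with denominator $q'$. Choose
$0\leq\hat l<q'$ as in (\ref{eq:l}), so that
$\|\hat l\omega'-m\rho\|\leq1/(2q')$, and put $l'=2\hat l$. Then
$(p',q',l')$ is a frame for $2m$.

\step{1} Four closed paths. Fix $i,a\in\{0,1\}$ and let
$\Theta_i=(\Z+\frac i2)/q'$. Modulo $1$, the points
$\vartheta_k=i/(2q')+k\omega'$ run through $\Theta_i$ with period $q'$.
Lift the three sequences $p\vartheta_k$, $q\vartheta_k$ and
$(\hat l-l)\vartheta_k$ from $\T^1$ to arithmetic progressions in $\R$
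with the smallest possible steps. Add $aK\psi(p'\vartheta_k)$ to the
third, and call the results $s_k,t_k,\zeta_k$. Since $q'\geq q^2$ and
$q,L'\geq L^2$, we have
\[
 \frac1{2L}\leq|s_{k+1}-s_k|\leq\frac2L,\qquad
 |t_{k+1}-t_k|\leq\frac2{L^2},\qquad
 |\zeta_{k+1}-\zeta_k|\leq\frac{5+4K}{L^2}.
\]
After $q'$ steps all three sequences have changed by integers. So if
$L_0$ is large, Lemma \ref{lem:path} applies to the piecewise linear
functions with $t(s_k)=t_k$ and $\zeta_0(s_k)=\zeta_k$. With the
resulting $\zeta$, the formula
\[
 \beta_{i,a}(\vartheta_k)=aK\psi(p'\vartheta_k)+\zeta(s_k)-\zeta_k
\]
defines a $1$-periodic function on $\Theta_i$. For all
$\vartheta\in\Theta_i$ it satisfies
\begin{gather}
 |\beta_{i,a}(\vartheta)-aK\psi(p'\vartheta)|\leq1,\qquad
 |\beta_{i,a}(\vartheta+\omega')-\beta_{i,a}(\vartheta)|\leq C/L,
 \label{eq:beta}\\
 \mathrm{dist}\big((q\vartheta,p\vartheta,
 (\hat l-l)\vartheta+\beta_{i,a}(\vartheta)),\Wall\big)\geq4\eps .
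 \label{eq:safe}
\end{gather}

\step{2} The map $h$. Fix a lift $F$ of a smooth circle diffeomorphism
such that $|F(z)-\lfloor z\rfloor|<\eps/4$ whenever $\|z\|\geq\eps$. Put
$\chi_0=1-\chi$, $\chi_1=\chi$, $\lambda_0=1-1/K$ and $\lambda_1=1/K$.
Let $\gamma_{i,a}(\theta)=\hat l\vartheta+\beta_{i,a}(\vartheta)$, where
$\vartheta$ is a point of $\Theta_i$ nearest to $\theta$, and define
\begin{equation}\label{eq:h}
 h_\theta^{-1}(z)=\hat l\theta+
 \sum_{i,a}\chi_i(q'\theta)\,\lambda_a\,F(z-\gamma_{i,a}(\theta)).
\end{equation}
This expression is $1$-periodic in $\theta$. It is smooth, because
$\chi_i(q'\theta)$ vanishes near the jumps of $\gamma_{i,a}$, and its
$z$-derivative is at least $\min F'$. So $h\in\G$. Writing
$h^{-1}=\id+u$, we have
\[
 u(\theta,z)=\sum_{i,a}\ \sum_{\vartheta\in\Theta_i}
 \Psi_{i,a}\big(q'(\theta-\vartheta),\,z-\hat l\vartheta,\,
 \beta_{i,a}(\vartheta)\big),
\]
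where
$\Psi_{i,a}(v,z,\beta)=\chi_i(v+\frac i2)\lambda_a
[\hat lv/q'+F(z-\beta)-z]$ for $|v|<\frac12$, and $\Psi_{i,a}=0$
otherwise. These functions are smooth and $1$-periodic in $z$. For
$|\beta|\leq K+1$ their derivatives are bounded by absolute constants.
This gives the first estimate in (a).

In the sum for $u\circ R_{m\rho}$, replace $\vartheta$ by
$\vartheta+\omega'$. Compared with the sum for $u$, the three arguments
of $\Psi_{i,a}$ are then shifted by at most $1/q'$, $1/(2q')$ (mod $1$)
and $C/L$. Hence $\|u\circ R_{m\rho}^{\pm1}-u\|_j\leq C_j/L$. Since
$\Delta_{m\rho}h=h\circ(\id+u\circ R_{m\rho}^{-1})$, the second estimate
in (a) follows.

\step{3} The new walls. Suppose $H(ehg)^{[m]}(\theta,y)\in U$, and put
$z=h_\theta g_\theta(my)$. Then $(q\theta,p\theta,e_\theta(z)-l\theta)$
is within $\eps$ of $\Wall$. On the other hand, (\ref{eq:safe}) and
$q/q'\leq\eps$ show that
$(q\theta,p\theta,\gamma_{i,a}(\theta)-l\theta)$ is $3\eps$-far from
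$\Wall$. Therefore $\|z-\gamma_{i,a}(\theta)\|\geq\eps$ for all $i,a$.

From now on $\chi$ and $\chi_i$ are evaluated at $q'\theta$, and $\psi$
at $p'\theta$. By (\ref{eq:beta}),
$|\gamma_{i,a}(\theta)-\hat l\theta-aK\psi|\leq2$. So the integers
\[
 n_{i,a}=\lfloor z-\gamma_{i,a}(\theta)\rfloor-\lfloor z-\hat l\theta\rfloor
\]
satisfy $|n_{i,a}+aK\psi|\leq3$. By (\ref{eq:h}) and the choice of $F$,
the number $2my-l'\theta$ has distance less than $\eps$, mod $1$, from
$\zeta=2\sum\chi_i\lambda_an_{i,a}$. Put
\[
 n=n_{1,0}-n_{0,0},\qquad k_i=n_{i,1}-n_{i,0},\qquad n'=k_1-k_0 .
\]
Then $|n|\leq6$, $|k_i+K\psi|\leq6$, $|n'|\leq12$, and
\[
 \zeta\equiv2n\chi+\tfrac2K(\chi_0k_0+\chi_1k_1)
 =2(n+n'/K)\chi+2k_0/K\pmod1 .
\]
The first expression gives (\ref{eq:w1}) and the second gives
(\ref{eq:w2}). Thus $(q'\theta,p'\theta,\zeta)\in\Wall$, which proves
(b).
\qed

This is already enough to answer the question of \cite{JK} in the class
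in which it was asked.

\begin{thm}\label{thm:bv}
For every irrational $\omega$ and every $\rho$ there is a non-minimal
$T\in\Tbv$ with $\rho_T=\rho\bmod1$ which is semi-conjugate to $R_\rho$.
Its fibre maps are $C^\infty$ diffeomorphisms and depend continuously on
$\theta$ in the $C^\infty$ topology.
\end{thm}
\proof
Take $H_0=\id$, $m_n=2^n$ and pairs $(p_n,q_n)$ of size $L_n$ with
$L_{n+1}\geq q_n$. Let $U$ be the largest set confined by $H_0$ in an
initial frame, and let $h_n$ be given by Lemma \ref{lem:steer}. By (b),
every $H_n$ confines $U$. By (a) with $d=0$, the fibre derivatives of
$H_n^{\pm1}$ have bounds which do not depend on the chosen pairs. So
(\ref{eq:phi}) and (C3) give
$\sup_\theta\|(\phi_n)_\theta-\id\|_{C^n}\leq C(n)/L_n$, with $C(n)$
independent of the pairs. Choose $L_n\geq2^nC(n)$ and apply Lemmas
\ref{lem:limit} and \ref{lem:avoid}.
\qed

\section{Amplifiers}\label{sec:amp}

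The maps $\phi_n$ just constructed have large $\theta$-derivatives. We
will remove these by modifying $h_n$, so that $\Delta h_n$ is supported
in fibres where conjugation by $H_n$ shrinks it by a very large factor.
For this we build suitable contractions into $H_n$.

From now on $\omega$ is Diophantine. Fix an integer $\tau\geq2$ such that
\begin{equation}\label{eq:dio}
 \|k\omega\|\geq X^{-\tau}\qquad\text{for }1\leq k\leq X\text{ and all
 large }X .
\end{equation}
Consecutive denominators of $\omega$ satisfy
$q_{n+1}\leq1/\|q_n\omega\|$, so $[X,X^\tau]$ contains a denominator for
all large $X$. In this section we fix integers $d\geq3$ and $J\geq d+2$,
and $N$ is a large integer. Constants $C$, and the meaning of ``large'',
may depend on $\omega$, $d$ and $J$, but on nothing else.

\topic{The vector fields.} Choose a smooth even function
$w:\T^1\to[0,2]$ which is positive except at $0$, equals
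$|z|^3e^{-1/z^2}$ near $0$, and satisfies $w(z)+w(z+\frac12)=2$. Put
\[
 Y(z)=-w(z)\int_{1/2}^z\frac{dy}{w(y)}\qquad(0<z<1).
\]
Near $0$, $Y$ differs from $z^3/2$ by a flat function, so $Y$ is smooth
on $\T^1$. Its zeros are $0$ and $\frac12$, with $Y'(0)=0$ and
$Y'(\frac12)=-1$, and we have $Yw'-Y'w=w$.

Fix an integer $B\geq4/\eps$. For $\iota\in\{0,1\}$ let
$w_\iota(z)=w(Bz+\frac\iota2)$ and
$Y_\iota(z)=B^{-1}Y(Bz+\frac\iota2)$, and let $D_\iota^s=\exp(sY_\iota)$.
Then $w_0+w_1=2$, the map $D^s_\iota$ moves points by at most $1/B$, and
\begin{equation}\label{eq:affine}
 (D_\iota^s)'\,w_\iota=e^{-s}\,w_\iota\circ D^s_\iota,\qquad
 D_\iota^s\exp(tw_\iota)D_\iota^{-s}=\exp(te^{-s}w_\iota).
\end{equation}
Moreover $\sup(D^s_\iota)'=e^{o(s)}$ as $s\to+\infty$. Indeed,
$Y_\iota'\leq0$ at the zeros of $Y_\iota$, and orbits spend a bounded
time outside any given neighbourhood of the zeros.

Next, let $Z$ be either $0$ or one of the $2N$ functions
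\[
 Z(z)=\kappa_n\frac{\sin(2\pi nz+\varphi)}{2\pi n},\qquad
 \kappa_n=B^{-1}n^{-J},\quad1\leq n\leq N,\quad\varphi\in\{0,\tfrac\pi2\}.
\]
In the latter case $g=\exp Z$ covers a M\"obius map and satisfies
\begin{equation}\label{eq:mobius}
 1/g'(z)=\cosh\kappa_n-\sinh\kappa_n\cos(2\pi nz+\varphi).
\end{equation}
The functions $Z$ and $g-\id$ are bounded by $C$ in $C^{J+1}$ and by $CN$
in $C^{J+2}$. Consider the $4N+2$ pulled back vector fields
$X=(w_\iota\circ g)/g'$, where $g=\exp Z$. They are bounded by $C$ in
$C^J$ and by $CN$ in $C^{J+1}$. We list them in some order and repeat the
list $J$ times. This gives $X_1,\ldots,X_P$ with $P=J(4N+2)$, where $X_k$
comes from $Z_k$ and $\iota_k$.

\begin{lem}\label{lem:factor}
Let $N$ be large and $W\geq1$. Every $f\in\G$ with
$\|f-\id\|_J\leq N^{-2d-8}$ can be written as
\[
 f=E\,\exp(t_PX_P)\cdots\exp(t_1X_1),
\]
where $E\in\G$, the $t_k$ are smooth functions of $\theta$, and
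\[
 \|E-\id\|_d\leq N^{-J},\qquad\sum_k\|t_k\|_d\leq N^{-1}.
\]
If $f_\theta=\id$, then $E_\theta=\id$ and all $t_k(\theta)$ vanish.
\end{lem}
\proof
Let $f=\id+u$ with $\|u\|_J\leq\eta\leq N^{-2d-8}$. The Fourier
coefficients of $u$ in $z$ at frequency $n\geq1$ are functions of
$\theta$ with $\|\cdot\|_d$-norm at most $C\eta n^{d-J}$. If $v$ is the
part of $u$ with frequencies at most $N$, then
\[
 \|u-v\|_d\leq C\eta N^{d+1-J}.
\]
The two fields $X$ belonging to the same $g$ have sum $2/g'$. So by
(\ref{eq:mobius}), $\cos(2\pi nz+\varphi)$ is a linear combination of
four of the fields, with coefficients at most $Cn^J$, and
$1=\frac12(w_0+w_1)$. Using one copy of the list we obtain
\[
 v=\sum_kV_k,\qquad V_k=t_kX_k,\qquad\|t_k\|_d\leq C\eta N^{d+1},
\]
with $t_k(\theta)$ linear in $u(\theta,\cdot)$. Hence
$\sigma=\sum_k\|V_k\|_{J+1}\leq C\eta N^{d+3}$.

Let $\Phi$ be the product of the maps $\exp V_k$, with indices decreasing
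from left to right. By (C1) and (C2), composing a partial product of
$\Phi^{-1}$ with the next factor $\exp(-V_k)$ adds $-V_k$ to it, up to an
error of $\|\cdot\|_J$-norm at most $C\sigma\|V_k\|_{J+1}$. Thus
$\|\Phi^{-1}-\id+v\|_J\leq C\sigma^2$. Consequently
$f_1=(\id+v)\Phi^{-1}$ satisfies
\[
 \|f_1-\id\|_J\leq C\sigma^2\leq C\eta^2N^{2d+6}\leq\eta/N .
\]
We have $f=E_1f_1\Phi$, where $E_1=f(\id+v)^{-1}$ satisfies
$\|E_1-\id\|_d\leq C\eta N^{d+1-J}$.

Repeat the argument with $f_1$ and the second copy of the list, and so
on. After $J$ rounds we have the required product, with
$E=E_1\cdots E_Jf_J$ and $\|f_J-\id\|_J\leq\eta N^{-J}$. By (C2),
$\|E-\id\|_d\leq C\eta N^{d+1-J}\leq N^{-J}$, and
$\sum_k\|t_k\|_d\leq C\eta N^{d+2}\leq N^{-1}$. Every operation was
carried out fibre by fibre, which gives the last assertion.
\qed

\topic{Construction of the amplifier.} Fix $\alpha\in\R$ and write
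$R=R_\alpha$ and $\Delta=\Delta_\alpha$. Let $I=[-N^{-4\tau},N^{-4\tau}]$.
By (\ref{eq:dio}) the intervals $2I+n\omega$, $0\leq n\leq N^3$, are
disjoint. Let $\beta:\T^1\to[0,1]$ be a rescaling of a fixed smooth bump
function, equal to $1$ on $I$ and supported in the interior of $2I$.

For $k=1,\ldots,P$ in turn, move a pair $(\sigma,\lambda)$ as follows, in
steps of size at most $1/N$. Start at $(0,0)$, raise $\lambda$ to $1$,
then raise $\sigma$ to $J\log N$, and then retrace the path to $(0,0)$.
Altogether this takes $n_*\leq CN^2\log N\leq N^3$ steps. Let
$(\sigma_n,\lambda_n)$ be the position at time $n$, and let $n_k$ be the
time at which the $k$-th excursion is at $(J\log N,1)$. The
\emph{amplifier} $A\in\G$ for $(J,N,\alpha)$ is defined by
\[
 A=R^n\,\exp(\sigma_n\beta Y_{\iota_k})\exp(\lambda_n\beta Z_k)\,R^{-n}
 \qquad\text{over }2I+n\omega
\]
when $n$ belongs to the $k$-th excursion, and by $A=\id$ elsewhere. It
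has the following properties for large $N$.
\begin{itemize}
\item[(A1)] $A$ moves points by at most $2/B$, and
$\|\Delta A-\id\|_J\leq C/N$ if $W\geq N^{4\tau}$.
\item[(A2)] For $j\leq J$ we have $|A|_j\leq N^{C_jJ}$, with $C_j$
depending only on $j$ and $\tau$. Also $\sup\partial_zA_\theta=N^{o(1)}$
as $N\to\infty$.
\item[(A3)] $A=\id$ over $I+n_*\omega$. Over $I+n_k\omega$, for any
function $t$ of $\theta$,
\[
 A\,R^{n_k}\exp(tX_k)R^{-n_k}A^{-1}
 =R^{n_k}\exp(N^{-J}tw_{\iota_k})R^{-n_k}.
\]
\end{itemize}
For (A1), note that $\lambda$ changes only while $\sigma=0$. So over
$2I+n\omega$ the map $\Delta A$ equals $R^n\exp(\beta V)R^{-n}$, where
$V$ is $(\sigma_n-\sigma_{n-1})Y_{\iota_k}$ or
$(\lambda_n-\lambda_{n-1})Z_k$. Property (A2) follows from Gronwall's
bound $C_je^{C_j|s|}$ for the derivatives of
$(s,z)\mapsto D^s_\iota(z)$, and from $\sup(D_\iota^s)'=e^{o(s)}$.
Property (A3) follows from (\ref{eq:affine}), because
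$\exp(tX_k)=\exp(-Z_k)\exp(tw_{\iota_k})\exp(Z_k)$.

The next lemma is the key to the smooth construction. The smallness which
it requires does not involve $J$, while the smallness which it produces
does.

\begin{lem}\label{lem:realize}
Let $N$ be large and $W\geq N^{5\tau^2+4\tau}$. Suppose $h\in\G$
satisfies
\begin{equation}\label{eq:slow}
 \|\Delta h-\id\|_J\leq N^{-5\tau^2-2d-9}.
\end{equation}
Then there is $e\in\G$ such that
\[
 \|e^{\pm1}-\id\|_d\leq N^{-1/2},\qquad
 \|A\,\Delta(eh)\,A^{-1}-\id\|_d\leq N^{1-J}.
\]
\end{lem}
\proof
We first move $\Delta h$ into the fibres over $I$, and then distribute it
along the tower over $I$.

\step{1} Put $Q=N^{5\tau^2}$ and $\beta_1(\theta)=\beta(2\theta)$ for
$\theta\in I$, with $\beta_1=0$ elsewhere. Then $\beta_1=1$ on
$\frac12I$, and $\beta_1$ is supported in the interior of $I$. There is a
denominator $q\in[N^{5\tau},Q]$, and any $q$ consecutive points of an
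orbit of the rotation meet every interval of length $3/q$. Therefore the
products
\[
 \Pi_k(\theta)=\prod_{j=0}^k\big(1-\beta_1(\theta-j\omega)\big)
\]
vanish identically for $k\geq Q-1$. As $W\geq QN^{4\tau}$, we have
$W^{-\mu}|\beta_1^{(\mu)}|\leq CQ^{-\mu}$ for $1\leq\mu\leq d$. So
$\|\Pi_k\|_J\leq C$ by Leibniz' rule.

Write $S=hRh^{-1}=(\Delta h)R$ and $(\Delta h)^{-1}=\id+v$, and put
\[
 u=\sum_{k=0}^{Q-1}\Pi_k\cdot(v\circ S^{-k}).
\]
The map $R^kS^{-k}$ is a product of $k$ conjugates of $\id+v$ by
translations. Hence (C1), (C2) and (\ref{eq:slow}) give
$\|u\|_J\leq CN^{-2d-9}$, and $e_1=\id+u$ lies in $\G$. By construction
$u=(1-\beta_1)(v+u\circ S^{-1})$, whereas
$Re_1S^{-1}=\id+v+u\circ S^{-1}$. It follows that
\[
 f=\Delta(e_1h)=e_1(Re_1S^{-1})^{-1}
\]
is the identity wherever $\beta_1=0$, and that
$\|f-\id\|_J\leq CN^{-2d-9}\leq N^{-2d-8}$.

\step{2} Factor $f$ by Lemma \ref{lem:factor}. All factors are supported
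over the interior of $I$. For $0\leq n<n_*$ let $f_n$ be the ordered
product of those $\exp(t_kX_k)$ with $n_k\leq n$, and let $f_{n_*}=f$.
Define
\[
 e_2=R^nf_nf^{-1}R^{-n}\quad\text{over }I+n\omega\qquad(0\leq n\leq n_*),
\]
and $e_2=\id$ elsewhere. For $e=e_2e_1$, (C2) gives
$\|e^{\pm1}-\id\|_d\leq C/N$. Moreover
$\Delta(eh)=e_2f\,(Re_2R^{-1})^{-1}$. This map equals
$R^nf_nf_{n-1}^{-1}R^{-n}$ over $I+n\omega$ for $1\leq n\leq n_*$, and it
is the identity elsewhere, in particular over $I$. In other words,
$\Delta(eh)$ equals $R^{n_k}\exp(t_kX_k)R^{-n_k}$ over $I+n_k\omega$,
equals $R^{n_*}ER^{-n_*}$ over $I+n_*\omega$, and is the identity on all
other fibres. Now (A3) gives
$\|A\Delta(eh)A^{-1}-\id\|_d\leq CN^{-J}$.
\qed

\section{The smooth counterexamples}\label{sec:smooth}

By (A1), an amplifier of much larger size than $A$ satisfies
(\ref{eq:slow}). So each amplifier can be used to build the next one at
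very little cost, together with the map from Lemma \ref{lem:steer}. It
remains to choose the exponents in the right order.

Let $r\geq1$ be the order of differentiability which is being controlled,
and put $d=r+2$. For large $N$ let $X=N^{5\tau^2+2d+10}$. By Dirichlet's
theorem and (\ref{eq:dio}) there is a pair $(p,q)$ of size
$L\in[X,X^\tau]$ with $q\leq L^{2\tau}$. We fix one and call it the pair
of $(r,N)$. With
\[
 c_r=2\tau^2(5\tau^2+2r+16),
\]
the pairs of $(r,N)$ and of $(r+1,N)$ both satisfy $q\leq N^{c_r}$. We
also put
\[
 b_r=15\,C_r^2c_r,\qquad J_r=4\,C_rb_rc_r ,
\]
where $C_r$ is a non-decreasing sequence of positive integers, depending
only on $r$ and $\tau$, which is specified in the proof below.

\begin{definition}[Stages]
A \emph{stage of order $r$ and size $N$} consists of $G\in\G$ and an
integer $1\leq m\leq N$ such that $|G|_{r+1}\leq N^{b_r}$. Its conjugacy
is $H=GA^{[m]}$, where $A$ is the amplifier for $(J_r,N,m\rho)$.
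\end{definition}
Given such a stage, let $r'\in\{r,r+1\}$ and $N'=N^{b_r}$. We consider
two ways of continuing.
\begin{itemize}
\item[(I)] $M=2$, and $h$ is the map of Lemma \ref{lem:steer}, for a
frame for $m$ which extends the pair of $(r,N)$, and for the pair of
$(r',N')$. The lemma applies since $L'\geq N'\geq q$.
\item[(II)] $M=\lfloor N^{1/J_r}\rfloor$ and $h=\id$.
\end{itemize}
In both cases put $m'=Mm\leq N'$, and let $A'$ be the amplifier for
$(J_{r'},N',m'\rho)$.

\begin{prop}\label{prop:step}
If $N\geq N_0(r)$, there is $e\in\G$ with $\|e-\id\|_0\leq N^{-1/2}$ and
$\partial_ze_\theta\leq2$ such that
\[
 G'=G(Aeh)^{[m]},\qquad H'=G'A'^{[m']}=H(ehA'^{[M]})^{[m]}
\]
have the following properties.
\begin{itemize}
\item[(i)] $H'R_\rho H'^{-1}=\phi\,HR_\rho H^{-1}$ with
$\|\phi-\id\|_{C^r}\leq1/N$.
\item[(ii)] $\log_{N'}|G'|_j\leq\frac13(\log_N|G|_j+b_r)$ for
$j\in\{r+1,r+2\}$.
\end{itemize}
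\end{prop}
\proof
Write $b,c,J$ for $b_r,c_r,J_r$, and use the norms with $d=r+2$ and
$W=N'^c=N^{bc}$. This weight is at least $q'$, $N'^{4\tau}$ and
$N^{5\tau^2+4\tau}$. Let $\Delta=\Delta_{m\rho}$. By (\ref{eq:delta}),
(A1) and $J_{r'}\geq J$,
\[
 \|\Delta(A'^{[M]})-\id\|_J\leq CM^J/N'\leq CN/N'\leq C/L .
\]
By (\ref{eq:delta}), (C3) and Lemma \ref{lem:steer}(a), the same bound
$C/L$ holds for $\Delta(hA'^{[M]})$. Here $C$ depends only on $r$ and
$\omega$. As $L\geq N^{5\tau^2+2d+10}$, the map $hA'^{[M]}$ satisfies
(\ref{eq:slow}) for large $N$. Let $e$ be given by Lemma
\ref{lem:realize}.

By (\ref{eq:phi}), $\phi=G\,\Xi^{[m]}G^{-1}$ with
$\Xi=A\,\Delta(ehA'^{[M]})A^{-1}$. We know that
$\|\Xi-\id\|_d\leq N^{1-J}$, so
$\|\Xi^{[m]}-\id\|_{C^r}\leq C(mW)^rN^{1-J}$. Furthermore $|e|_{r+2}$ and
$|h|_{r+2}$ are at most $CW^{r+2}$, and $m\leq N\leq W$. Together with
(\ref{eq:poly}) and (A2) this gives
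\begin{equation}\label{eq:costs}
 \|\phi-\id\|_{C^r}\leq(|G|_{r+1}W)^{C_r}N^{-J},\qquad
 |G'|_j\leq(|G|_j\,N^JW)^{C_r}
\end{equation}
for $j\in\{r+1,r+2\}$. The exponent $C_r$ comes only from (\ref{eq:poly})
and (A2) in orders at most $r+2$. It therefore \emph{does not depend on
$b$ or $J$}, and this is how we choose it. Multiplicative constants,
which do depend on $b$ and $J$, are absorbed by one extra factor $W$ once
$N\geq N_0(r)$.

The first bound in (\ref{eq:costs}) is at most
$N^{C_r(b+bc)-J}\leq N^{-1}$, which is (i). The second gives
\[
 \log_{N'}|G'|_j\leq\frac{C_r}b\big(\log_N|G|_j+J+bc\big)
 \leq\tfrac13\log_N|G|_j+5C_r^2c ,
\]
which is (ii).
\qed

We now iterate, starting from $r=1$, $G=\id$, $m=1$ and some
$N\geq N_0(1)$. We take $r'=r+1$ if
\[
 |G|_{r+2}\leq N^{b_r}\qquad\text{and}\qquad N'\geq N_0(r+1),
\]
and $r'=r$ otherwise. In either case (ii) shows that $(G',m')$ is a stage
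of order $r'$ and size $N'$. While $r$ stays constant, $N$ tends to
infinity, and by (ii) the upper limit of $\log_N|G|_{r+2}$ is at most
$b_r/2$. So the order is raised after finitely many steps.

Thus we obtain stages with orders $r_n\to\infty$ and sizes
$N_{n+1}\geq N_n^2$. Their conjugacies $H_n$ satisfy (\ref{eq:scheme})
with $h_n=ehA'^{[M]}$, and $\|\phi_n-\id\|_{C^{r_n}}\leq1/N_n$. By Lemma
\ref{lem:limit}, the $T_n$ converge to a $C^\infty$ diffeomorphism $T$,
and $\pi=\lim H_n^{-1}$ satisfies $\pi T=R_\rho\pi$. We are free to
enlarge the thresholds $N_0(r)$ in this construction. Option (I) now
gives our main result.

\begin{thm}\label{thm:main}
Let $\omega$ be Diophantine and $\rho\in\R$. There is a quasiperiodically
forced circle diffeomorphism $T$ of class $C^\infty$, with frequency
$\omega$ and $\rho_T=\rho\bmod1$, which is semi-conjugate to $R_\rho$ by
a fibre-preserving map and is not minimal. If $1,\omega,\rho$ are
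rationally independent, then $T$ has no regular invariant graph and is
topologically transitive.
\end{thm}
\proof
Extend the pair of the first stage to a frame, and let $U$ be the largest
set confined by $H_0$ in this frame. Use (I) at every step, each time
with the frame produced by the previous step. The maps $e$ and
$A'^{[2]}$ move points by at most $N^{-1/2}$ and $1/B$, hence by at most
$\eps/4$. By Lemma \ref{lem:steer}(b) every $H_n$ confines $U$, so $T$ is
not minimal by Lemma \ref{lem:avoid}. The last sentence follows from
Theorem \ref{thm:jk}.
\qed

Option (II) makes the semi-conjugacy invertible, but not regular.

\begin{thm}\label{thm:conj}
Let $\omega$ be Diophantine and let $1,\omega,\rho$ be rationally
independent. There is a quasiperiodically forced circle diffeomorphism
$T$ of class $C^\infty$ which is topologically conjugate to $R_\rho$, but
such that no homeomorphism $\pi$ with $\pi T=R_\rho\pi$ is H\"older
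continuous.
\end{thm}
\proof
Use (II) at every step, so that $h_n=eA'^{[M]}$ and $M=m_{n+1}/m_n$. This
map moves points by at most $2/M$. By (A2), its fibre derivative is at
most $2N'^{o(1)}\leq M/2$, provided $N_0(r)$ is large. Hence the numbers
$\Gamma_n=m_n^{-1}\sup\partial_y(H_n)_\theta$ satisfy
\[
 \Gamma_{n+1}\leq\Gamma_n/2,\qquad\sup|H_{n+1}-H_n|\leq\Gamma_n .
\]
So $H_n$ converges uniformly, as does $H_n^{-1}$, and $\pi$ is a
homeomorphism.

Let $\delta>0$ be the length of an interval on which $w_0\geq1$. We may
assume that $M\geq16/\delta$ at every step. Consider the $n$-th stage,
with parameters $N,m,b,J$, and a fibre over $I+n_k\omega$, where $Z_k=0$
and $\iota_k=0$. By (\ref{eq:affine}), the derivative of $A$ on this
fibre is at most $2N^{-J}$ on an interval of length $\delta$. As
$|G|_1\leq N^b$, the map $H_n$ sends a vertical interval of length
$\delta/m$ onto an interval $\Lambda$ of length at most $2N^{b-J}$. On
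the other hand,
\[
 \sup|\pi H_n-\id|\leq\sum_{i>n}\frac2{m_i}\leq\frac4{m_{n+1}}
 \leq\frac\delta{4m}.
\]
Thus $\pi(\Lambda)$ has length at least $\delta/(2m)\geq\delta/(2N)$.
Since $N\to\infty$ and $J-b\to\infty$ with $n$, the map $\pi$ is not
H\"older continuous. Any other conjugacy differs from $\pi$ by a
homeomorphism which commutes with the minimal translation $R_\rho$, that
is, by a translation.
\qed

Both theorems apply in particular when the vector $(\omega,\rho)$ is
Diophantine. They do not conflict with local linearisation results,
because already the first amplifier puts the system far from the
translation in the $C^1$ topology.

We end with what has not been decided. By Theorem \ref{thm:generic},
Theorem \ref{thm:main} does not extend to all irrational $\omega$, but we
do not know where among the Liouville numbers the transition takes place.
By Theorem \ref{thm:bv}, the H\"older condition in Theorem
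\ref{thm:generic} cannot be dropped. Finally, our construction relies on
cut-off functions and on fibre maps which are not projective. It
therefore says nothing about real-analytic systems or
$\mathrm{SL}(2,\R)$-cocycles, and in particular nothing about the
critical Harper map, which was proposed as a candidate for non-minimal
behaviour in \cite{JK}.

\end{document}
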